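\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Rigidity and absolute area zero]{Conformal rigidity and absolute area zero for circle domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the circle domains for which Koebe's uniformization is unique. A circle domain is conformally rigid if and only if every circle domain conformally equivalent to it has boundary of area zero. More precisely, every non-rigid circle domain is carried, by a homeomorphism of the sphere that is conformal in the domain, onto a circle domain whose boundary has positive area. Thus uniqueness fails only when Sibner's quasiconformal deformations are available, and then it fails in an infinite-dimensional family. The result replaces the rigidity conjecture of He--Schramm, which was disproved by Rajala. The proof is based on a convex energy whose minimizers produce conformal maps onto domains with uniformly fat convex holes.
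\end{abstract}
\maketitle

\section{Introduction}

A \emph{circle domain} is a domain in the Riemann sphere $\widehat\C$ whose complementary components are closed round disks or points. Koebe conjectured in 1908 that every domain is conformally equivalent to a circle domain. He--Schramm \cite{HS93} settled the countably connected case, and a proof in general has recently been announced by OpenAI \cite{OA1}. This paper concerns the other half of the problem, uniqueness. A circle domain is \emph{conformally rigid} if its only conformal maps onto circle domains are M\"obius transformations.

Many sufficient conditions for rigidity are known: countable connectivity \cite{HS93}, a boundary of $\sigma$-finite length \cite{HS94}, an integrability condition for the quasihyperbolic distance \cite{NY20}, and the $\mathit{CNED}$ condition of Ntalampekos \cite{N23b}, which contains the previous ones. In the other direction, Sibner \cite{Sib} showed that a circle domain whose boundary has positive area is not rigid, because one can place a Beltrami coefficient on the boundary.

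He and Schramm conjectured that rigidity is equivalent to the conformal removability of the boundary. The sufficiency of removability is the subject of the recent works \cite{OA2,N26}. Necessity is false: Rajala \cite{Raj} constructed a rigid circle domain whose boundary contains a non-removable Cantor set. The problem of characterizing rigid circle domains has therefore remained open; see \cite{NR} and the survey \cite{NY26}. Our first main result shows that Sibner's obstruction is the only one, provided that one looks for it in all circle models of the domain.

\begin{theorem}[Rigidity]\label{t:rigidity}
A circle domain $U$ is conformally rigid if and only if every circle domain conformally equivalent to $U$ has boundary of area zero.
\end{theorem}

It is not enough to look at $\partial U$ alone, since there are non-removable Cantor sets of area zero. The theorem is the counterpart for circle domains of a theorem of Ahlfors--Beurling \cite{AB}: all conformal embeddings of a domain in the sphere are M\"obius if and only if they all omit a set of area zero. As in that theorem, the criterion is conformally invariant rather than geometric. The proof in \cite{AB} uses the embedding that omits the largest area, whose image is in general not a circle domain.

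A conformal map between circle domains may turn a point into a circle \cite{GM}, so it need not extend to the boundary. Our second main result, which implies the first, shows that non-rigidity is nevertheless always witnessed by a homeomorphism.

\begin{theorem}[Deformation]\label{t:deformation}
Let $U$ be a circle domain that is not conformally rigid. Then there is a homeomorphism $F\colon\widehat\C\to\widehat\C$, conformal on $U$, such that $F(U)$ is a circle domain whose boundary has positive area.
\end{theorem}

\begin{corollary}\label{c:main}
For a circle domain $U$ the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $U$ is conformally rigid.
\item Every homeomorphism of $\widehat\C$ that maps $U$ conformally onto a circle domain agrees on $U$ with a M\"obius transformation.
\item The circle domains conformally equivalent to $U$ fall into at most countably many M\"obius classes.
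\end{enumerate}
If they fail, there is a compact set $K$ of positive area such that the open unit ball of $L^\infty(K)$ parametrizes conformal maps of $U$ onto circle domains, no two of which differ by a M\"obius transformation.
\end{corollary}

Condition (ii) says that rigidity is a removability property after all, for the homeomorphisms that keep the boundary circles round. When $\partial U$ is totally disconnected, it is ordinary conformal removability.

We describe the proof. Let $D_i$ be the complementary disks of $U$. For a map $H\colon\overline U\to\R^2$, let $r_i(H)$ be the radius of the smallest closed disk containing $H(\partial D_i)$. We study the convex energy
\[
\int_U|DH|^2+2\pi\sum_i r_i(H)^2,
\]
renormalized at infinity. A non-M\"obius map $g$ of $U$ onto a circle domain gives a linear constraint on $H$ that the identity violates. The constrained minimizer $H$ (Section \ref{s:var}) yields a conformal map $f$ of $U$ with
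\[
\area(\C\setminus f(U))=\int_U|\partial_{\bar z}H|^2+\pi\sum_i r_i(H)^2.
\]
Wherever the constraint is not imposed, $f$ sends points to points and sends $D_i$ to a uniformly fat convex set of area at most $\pi r_i(H)^2$ (Section \ref{s:map}). We release the constraint so that this description holds everywhere in the limit, while $H$ hardly moves (Section \ref{s:release}). The surplus area must then lie on the point components, and it survives when the convex holes are made round (Section \ref{s:rigidity}).

The scheme owes much to the work of Hu--Liu \cite{HL} on removable Jordan arcs. From there we take the minimization in two charts, the convex potential that turns a minimizer into a conformal map, and the release of the constraint by a fixed point argument and a length estimate. According to \cite{HL}, a Sobolev condition in a second chart also occurs in \cite{OA2}. There are no circles to preserve in \cite{HL}, and Rajala's example shows that circles change the problem. The main new ingredients here are the circumradius term, the resulting description of the holes, and the area identity. We also have to work with a second chart $g$ that has no continuous extension. A related extremal problem, with circumscribed squares, was used by Bonk \cite{Bonk} for finitely connected domains. We do not use the results of \cite{OA1,OA2}.

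\section{Preliminaries}\label{s:prelim}

We identify $\C$ with $\R^2$ and use the Euclidean metric unless otherwise stated. The spherical metric is denoted by $\sigma$, and $|DH|$ is the Hilbert--Schmidt norm.

Through Proposition \ref{p:convex} we fix a circle domain $U$ with $\infty\in U$ and $\area(\partial U)=0$. We also fix a conformal map $g$ of $U$ onto a circle domain $U'$ with $g(\infty)=\infty$. The closed complementary disks of $U$ are $D_i=\overline B(z_i,a_i)$, $i\in I\subset\N$. The set of point components is $E$, and $X=\overline U\setminus\{\infty\}$.

\subsection{Complementary components}
Let $\varphi$ be a homeomorphism between two domains that fixes $\infty$. It induces a homeomorphism of the spheres obtained by collapsing each complementary component to a point. For a set $A$, let $\varphi^*(A)$ consist of the image of the part of $A$ in the domain, together with the components corresponding to those that meet $A$. The following facts are standard; compare \cite[Section 3]{N23b}.
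\begin{enumerate}[(F1)]
\item $\varphi^*$ preserves connectedness, compactness, and decreasing intersections of compact sets.
\item For a complementary component $q$, the cluster set of $\varphi$ at $q$ is $\partial\varphi^*(q)$.
\item If a path meets both a domain and a complementary component $q$, then $q$ contains a limit of points of the path that lie in the domain.
\end{enumerate}
A \emph{cell} is a bounded Jordan region $G$ with smooth boundary in $U$. Every neighborhood of a complementary component of $U$ contains a cell around that component. If $G$ is a cell, then $G\cap U$ is connected and $\varphi^*(G)$ is the bounded region enclosed by $\varphi(\partial G)$.

\subsection{Almost every arc}
A property holds for \emph{almost every arc} if there is a non-negative Borel function $\rho_0\in L^2(\C)$ such that it holds for all rectifiable simple arcs $\gamma\subset\C$ with $\int_\gamma\rho_0\,ds<\infty$. Equivalently, the exceptions have $2$-modulus zero. The property then holds on all subarcs of almost every arc, and of almost every circle with a given center.

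\begin{lemma}\label{l:ae}
\begin{enumerate}[\upshape(i)]
\item If $(w_q)\in\ell^2$ is indexed by the complementary components of $U'$, then $\sum_{q\cap\gamma\ne\emptyset}|w_q|<\infty$ for almost every arc $\gamma$.
\item If $\mu$ is a $\sigma$-finite Borel measure on $\C$, then $\mu(\gamma)=0$ for almost every arc $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost every arc avoids a given countable set. Hence we may ignore point components in (i), and assume in (ii) that $\mu$ is finite and has no atoms.

For (i), the function $\sum_q|w_q|\chi_{2q}/\diam q$ lies in $L^2$ by Bojarski's lemma \cite[Lemma 2.1]{N23b}. An arc leaves $2q$ for all but finitely many of the disks $q$ that it meets, and each of these contributes at least $|w_q|/2$ to the line integral.

For (ii), put $\rho_\delta(x)=\mu(B(x,\delta))/\delta$. By Fubini's theorem, $\int_\gamma\rho_\delta\,ds\ge\mu(\gamma)$ if $\diam\gamma>2\delta$, and $\|\rho_\delta\|_2^2\le\pi\mu(\C)\sup_x\mu(B(x,\delta))\to0$. Take $\rho_0=\sum_n\rho_{\delta_n}$ with $\delta_n\to0$ fast enough.
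\end{proof}

The next lemma is a form of an estimate of Schramm \cite{Sch}. For $x\in\partial U$, let $D(x)$ be the disk $D_i$ containing $x$, with $D(x)=\emptyset$ if $x\in E$.

\begin{lemma}\label{l:circles}
Given $x\in\partial U$ and $M,\delta,s_1>0$, there is $s_0>0$ with the following property. If $\int_{U\cap B(x,s_1)}\rho^2+\sum w_i^2\le M$, then for a set of $s\in(s_0,s_1)$ of positive measure the circle $S=\partial B(x,s)$ satisfies
\[
\int_{S\cap U}\rho\,ds+\sum_{D_i\cap S\ne\emptyset,\ D_i\ne D(x)}w_i<\delta .
\]
\end{lemma}

\begin{proof}
Choose $N$ disjoint annuli $\{t<|z-x|<2t\}$ in $B(x,s_1)$ so that no disk other than $D(x)$ meets two of them. One of them, $A$, satisfies $\int_{A\cap U}\rho^2+\sum w_i^2\le M/N$, where the sum is over the disks $D_i\ne D(x)$ meeting $A$. The radii $s\in(t,2t)$ for which $S$ meets such a disk form an interval of length at most $2\area(D_i\cap A)^{1/2}$. By the Cauchy--Schwarz inequality, the average of our expression over $s\in(t,2t)$ is at most $C(M/N)^{1/2}$.
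\end{proof}

\subsection{Transboundary absolute continuity}
Everything in this subsection also applies with $\id$ in place of $g$. A continuous function $h\colon X\to\R$ has \emph{finite energy} if it is locally in $W^{1,2}$ on $U\cap\C$, its gradient is square integrable on bounded subsets of $U$, and $(\osc_{\partial D_i}h)\in\ell^2$. For a set $\gamma$ in the plane of $U'$ put
\[
\gamma^*=X\cap(g^{-1})^*(\gamma).
\]
If $\gamma$ is an arc, then $\gamma^*$ is a continuum. We say that a function $h$ of finite energy is \emph{$g$-AC on a set $A$} if $h(\gamma^*\cap E\cap A)$ has Lebesgue measure zero for almost every arc $\gamma$. For maps into $\R^2$ these terms refer to both coordinates. Smooth functions are $\id$-AC on $\C$ because $\area(E)=0$.

\begin{lemma}\label{l:ac}
Let $W\subset\C$ be open and let $h$ have finite energy. If $h$ is $g$-AC on $W$, then for almost every arc with $\gamma^*\subset W$,
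\begin{equation}\label{e:ug}
\osc_{\gamma^*}h\le\int_{\gamma\cap U'}|\nabla(h\circ g^{-1})|\,ds+\sum_{\partial D_i\subset\gamma^*}\osc_{\partial D_i}h .
\end{equation}
Conversely, $h$ is $g$-AC on $W$ if there are a non-negative Borel function $\rho\in L^2_{\mathrm{loc}}(\C)$ and a non-negative sequence $(w_i)\in\ell^2$ such that
\begin{equation}\label{e:ug2}
|h(g^{-1}(a))-h(g^{-1}(b))|\le\int_{\gamma\cap U'}\rho\,ds+\sum_{\partial D_i\subset\gamma^*}w_i
\end{equation}
for almost every arc with $\gamma^*\subset W$ and endpoints $a,b\in U'$.
\end{lemma}

\begin{proof}
The interval $h(\gamma^*)$ is covered by $h(\gamma^*\cap U)$, the sets $h(\partial D_i)$ with $\partial D_i\subset\gamma^*$, and a null set. Since Sobolev functions are absolutely continuous on almost every arc, this gives \eqref{e:ug}.

For the converse, we may assume $w_i\ge\osc_{\partial D_i}h$. Fix an arc $\gamma$ for which the right side of \eqref{e:ug2} is finite and the hypothesis applies to all subarcs. The set of $t\in\gamma$ with $\{t\}^*\subset W$ is relatively open. Remove from it a compact subset of $\gamma\cap U'$ and finitely many sets $g^*(D_i)$. We obtain a relatively open set $O$ with $O^*\supset\gamma^*\cap E\cap W$ and
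\[
\int_{O\cap U'}\rho\,ds+\sum_{\partial D_i\subset O^*}w_i<\varepsilon .
\]
By \eqref{e:ug2} and (F3), each compact subarc $J\subset O$ satisfies
\[
\osc_{J^*}h\le\int_{J\cap U'}\rho\,ds+3\sum_{\partial D_i\subset J^*}w_i.
\]
Take finitely many disjoint such subarcs $J_k$, and call two of the sets $J_k^*$ adjacent if they share a circle $\partial D_i$. In a shortest chain of adjacent sets, each circle belongs to at most two members. Also, different connected clusters involve different circles. Summing the oscillations of $h$ over the clusters, we find that $h(\bigcup_kJ_k^*)$ has measure at most $6\varepsilon$. By exhaustion the same holds for $h(O^*)$.
\end{proof}

We record three consequences, for an open set $W$.
\begin{enumerate}[({A}1)]
\item If $h_1,h_2$ are $g$-AC on $W$ and $\Lambda$ is Lipschitz, then $\Lambda(h_1,h_2)$ is $g$-AC on $W$.
\item If $h$ has finite energy and agrees at each point with one of two functions that are $g$-AC on $W$, then $h$ is $g$-AC on $W$.
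\item Let $h_n$ be $g$-AC on $W$, with gradients bounded in $L^2$ on bounded subsets of $U$ and oscillations bounded in $\ell^2$. If $h_n\to h$ pointwise in $U\cap\C$ and $h$ has finite energy, then $h$ is $g$-AC on $W$.
\end{enumerate}
Property (A1) follows from Lemma \ref{l:ac}, and (A2) from the definition. For (A3), use Mazur's lemma to make convex combinations of the data in \eqref{e:ug} converge rapidly in $L^2_{\mathrm{loc}}\times\ell^2$. Fuglede's lemma and Lemma \ref{l:ae}(i) then give \eqref{e:ug2} for $h$.

We need the following theorem of Ntalampekos--Rajala.

\begin{theorem}[{\cite[Theorem 6.1]{NR}}]\label{t:NR}
Let $\varphi$ be a conformal map of a circle domain $\Omega$ onto a circle domain. Suppose that, outside a family of modulus zero, all curves $\gamma$ with endpoints $a,b\in\Omega$ satisfy
\[
\sigma(\varphi(a),\varphi(b))\le\ell_\sigma(\varphi\circ\gamma|_{\gamma^{-1}(\Omega)})+\sum_{q\cap\gamma\ne\emptyset}\diam_\sigma\varphi^*(q),
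\]
where $q$ ranges over the complementary components of $\Omega$. Then $\varphi$ is M\"obius.
\end{theorem}

\begin{lemma}\label{l:mobius}
Let $\psi$ be a conformal map of $U$ onto a circle domain with $\psi(\infty)=\infty$. If $\psi$ extends continuously to $X$ and is $g$-AC on $\C$, then $\psi\circ g^{-1}$ is M\"obius.
\end{lemma}

\begin{proof}
By (A1), the functions $\sigma(\psi,y)$ are $g$-AC on $\C$. Apply the first paragraph of the proof of Lemma \ref{l:ac} to them, for a countable dense set of points $y$. This gives the inequality of Theorem \ref{t:NR} for $\psi\circ g^{-1}$ on almost every arc. Almost every curve with distinct endpoints contains such an arc with the same endpoints.
\end{proof}

\section{A convex variational problem}\label{s:var}

For an open set $W\subset\C$, let $\A(W)$ be the set of maps $H\colon X\to\R^2$ of finite energy with $D(H-\id)\in L^2(U)$ that are $\id$-AC on $\C$ and $g$-AC on $W$. By (A1) this is an affine space. Let $\overline B(c_i(H),r_i(H))$ be the smallest closed disk containing $H(\partial D_i)$. The radius $r_i$ is a seminorm. We also write $r_q=r_i$ for $q=D_i$, and $r_q=0$ for a point component $q$.

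Fix a smooth radial cutoff $\chi$ of compact support that equals $1$ on an open disk containing $\partial U$, and define
\[
\E(H)=\int_U|D(H-\id)|^2+2\int_U\dv\bigl(\chi\,(H-\id)\bigr)+2\pi\sum_ir_i(H)^2 .
\]
Put $m(W)=\inf_{\A(W)}\E$. The energy is unchanged by adding a constant to $H$. If $H'=H$ outside a bounded set, then
\begin{equation}\label{e:difference}
\E(H')-\E(H)=\int_U\bigl(|DH'|^2-|DH|^2\bigr)+2\pi\sum_i\bigl(r_i(H')^2-r_i(H)^2\bigr).
\end{equation}
By the Poincar\'e inequality on an annulus, an upper bound for $\E(H)$ bounds both $\|D(H-\id)\|_{L^2(U)}$ and $\sum r_i(H)^2$. The function $m$ is increasing in $W$, and it is finite because $(1-\chi)\id\in\A(\C)$. Testing with the midpoint of $H,H'\in\A(W)$ gives
\begin{equation}\label{e:convex}
\|D(H-H')\|_{L^2(U)}^2\le2\E(H)+2\E(H')-4m(W).
\end{equation}

\begin{prop}\label{p:exist}
There is a unique minimizer $H_W\in\A(W)$ with $H_W-\id\to0$ at $\infty$. It is harmonic in $U\cap\C$. The family of all $H_W$ is equicontinuous and locally bounded on $X$. Uniformly in $W$, we have $H_W-\id=O(|z|^{-1})$ and $D(H_W-\id)=O(|z|^{-2})$.
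\end{prop}

\begin{proof}
Let $H_n$ be a minimizing sequence. By harmonic replacement, we may assume that $H_n$ is harmonic on the $n$-th member of an exhaustion of $U\cap\C$. By \eqref{e:convex}, after adding constants, $H_n$ converges to a harmonic map $H$, locally uniformly and in the Dirichlet norm.

Fix $x\in\partial U$ and $\delta>0$. Apply Lemma \ref{l:circles}, with $s_1$ small, together with \eqref{e:ug} for the chart $\id$. We obtain $s_0>0$, independent of $n$ and $W$, and circles $S_n=\partial B(x,t_n)$ with $s_0<t_n<s_1$ that have the following property. The map $H_n$ sends $S_n\cap X$, and the boundaries of all disks $D_i\ne D(x)$ meeting $S_n$, into one disk $\overline B(y_n,\delta)$. If $D(x)\ne\emptyset$, we can take $y_n\in H_n(\partial D(x))$.

Define $H_n'$ by composing $H_n$, on $X\cap B(x,t_n)$ only, with the nearest point projection onto $\overline B(y_n,\delta)$. Then $H_n'\in\A(W)$ by (A1) and (A2). No radius $r_i$ increases. Indeed, on a circle other than $\partial D(x)$ the map is either unchanged or composed with a $1$-Lipschitz map. On $\partial D(x)$ the values move towards $y_n$, so they stay in the old circumscribed disk. By \eqref{e:difference}, $H_n'$ is also minimizing, and by \eqref{e:convex} it has the same limit $H$. Hence $(y_n)$ is bounded, and
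\[
H(U\cap B(x,s_0))\subset\overline B(y,\delta)
\]
for every limit point $y$ of $(y_n)$.

It follows that $H$ extends continuously to $X$, with a modulus of continuity at $x$ independent of $W$. It also follows that $H(\partial D_i)$ lies in every subsequential limit of the circumscribed disks of $H_n(\partial D_i)$. Thus $r_i(H)\le\liminf r_i(H_n)$. By (A3) and Fatou's lemma, $H\in\A(W)$ is a minimizer. Uniqueness follows from \eqref{e:convex}. The remaining claims are standard estimates for harmonic functions with bounded Dirichlet integral.
\end{proof}

We extend each $H\in\A(W)$ continuously to $\C$ by coning:
\[
H(z_i+s(\zeta-z_i))=c_i+s(H(\zeta)-c_i),\qquad\zeta\in\partial D_i,\quad0\le s\le1 .
\]
Locally uniform convergence on $X$ implies locally uniform convergence of the extensions.

\begin{lemma}\label{l:injective}
Let $H$ be a minimizer $H_W$, or a locally uniform limit of such minimizers. Then $\det DH>0$ in $U\cap\C$, the map $H|_U$ is a homeomorphism onto a domain, and $H(q)=H^*(q)$ for each complementary component $q$ of $U$. In particular, $H$ is injective on $E$.
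\end{lemma}

\begin{proof}
We first show that for every unit vector $e$ and $t\in\R$, the set $\{e\cdot H>t\}$ has no bounded component. This is the maximum principle for $e\cdot H$ on bounded open sets. It passes to limits, so we may assume $H=H_W$.

Let $Z$ be a bounded component. Since $c_i$ lies in the convex hull of $H(\partial D_i)$, the set $Z$ is not contained in the interior of a disk $D_i$, and so it meets $U$. On $Z\cap X$, compose $H$ with the projection onto the half-plane $\{e\cdot y\le t\}$. The new map lies in $\A(W)$ and has strictly smaller Dirichlet integral. If $e\cdot c_i\le t$, the projection does not increase distances to $c_i$. If $e\cdot c_i>t$, then $D_i\cap\{e\cdot H>t\}$ is connected, so on $\partial D_i$ the map is either unchanged or composed everywhere with the projection. In both cases $r_i$ does not increase. This contradicts minimality.

By the behavior at infinity, $\{e\cdot H>t\}$ and $\{e\cdot H<t\}$ are therefore connected. At a critical point of the harmonic function $e\cdot H$, they would alternate in at least four sectors, which the Jordan curve theorem forbids. Hence $\det DH\ne0$, and the sign is determined at infinity. This is the Rad\'o--Kneser--Choquet argument, as used in \cite[Lemma 3.3]{HL}.

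Suppose that $H(w)=H(z)$ with $z\in U$ and $w\in\C\setminus\{z\}$. The set $\Omega_e=\{e\cdot(H-H(z))>0\}$ is connected and omits $w$. By the maximum principle, no Jordan curve in it surrounds $w$. Consider a path from $z$ to $\infty$ through $\Omega_e$ that ends along the ray $\R_+e$. The increment $\theta(e)$ of $\arg(\zeta-w)$ along it is independent of the path. Since $DH(z)$ is invertible and $H-\id$ vanishes at infinity, $\theta$ is continuous in $e$. But $\theta(e)\equiv\arg e-\arg(z-w)$ modulo $2\pi$, and the unit circle has no continuous argument. Thus no such $w$ exists.

So $H$ embeds $U$ and maps its complement into the complement of $H(U)$. By (F2) and connectedness, $H(q)\subset H^*(q)$. Equality holds because $H$ has degree one and is therefore onto.
\end{proof}

\begin{lemma}\label{l:small}
For each $N\in\N$ and $\eta>0$ there is $\delta>0$ with the following property. If $W\subset W'$ and $W'\setminus W$ is covered by $N$ sets of diameter at most $\delta$, then $m(W')\le m(W)+\eta$.
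\end{lemma}

\begin{proof}
By equicontinuity, both coordinates of $H=H_W$ map $E\cap(W'\setminus W)$ into a finite union $Y$ of intervals whose total length $\ell$ tends to $0$ with $\delta$, uniformly in $W$. Put $\lambda(t)=\int_0^t\chi_Y$. Let $0\le\chi_0\le1$ be a fixed smooth cutoff of compact support, equal to $1$ on a disk containing all the sets $H_W(\partial U)$. The map
\[
\Lambda(y)=y-\chi_0(y)\,(\lambda(y_1),\lambda(y_2))
\]
is $1$-Lipschitz on that disk, is $(1+C\ell)$-Lipschitz everywhere, and is the identity outside a fixed compact set. Moreover, $\Lambda\circ H$ takes finitely many values on $E\cap(W'\setminus W)$, so it lies in $\A(W')$. By \eqref{e:difference}, $\E(\Lambda\circ H)\le m(W)+C'\ell$ when $\ell\le1$.
\end{proof}

\section{The conformal map associated with a minimizer}\label{s:map}

In this section we write $H=H_W$, $c_i=c_i(H)$, and $r_i=r_i(H)$.

\subsection{The Euler--Lagrange equation}
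For $H'\in\A(W)$, the number $r_i(H')^2$ is the maximum of the variance of $H'$ over all probability measures $\nu_i$ on $\partial D_i$. The maximum is attained exactly when $H'$ has mean $c_i(H')$ and lies almost surely on its circumscribed circle. Hence $\E=\max_\nu\E_\nu$, where $\nu=(\nu_i)$ and $\E_\nu$ is obtained from $\E$ by replacing the squared radii with the variances.

The function $\E_\nu(H')$ is convex in $H'$. It is concave and continuous in $\nu$, which ranges over a compact convex set. By the minimax theorem \cite{Fan}, there is $\nu$ with $\inf_{\A(W)}\E_\nu=m(W)$. Since $\E_\nu(H)\le\E(H)=m(W)$, the map $H$ minimizes $\E_\nu$, and
\begin{equation}\label{e:nu}
\int(H-c_i)\,d\nu_i=0,\qquad|H-c_i|=r_i\quad\nu_i\text{-a.e.}
\end{equation}
The functional $\E_\nu$ is quadratic. So for every real function $\psi$ of bounded support that is $\id$-AC on $\C$ and $g$-AC on $W$,
\begin{equation}\label{e:EL}
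\int_UDH\,\nabla\psi+2\pi\sum_i\int\psi\,(H-c_i)\,d\nu_i=0 .
\end{equation}

\subsection{The convex potential}
Define positive semidefinite matrix-valued measures on $\R^2$ by
\begin{align*}
\int\phi\,d\Theta_i&=2\pi\int\!\!\int_0^1\phi(c_i+s(H-c_i))\,(H-c_i)(H-c_i)^T\,ds\,d\nu_i,\\
\int\phi\,d\Theta&=\int_U\phi(H)\,DH\,DH^T+\sum_i\int\phi\,d\Theta_i .
\end{align*}
The measure $\Theta$ is locally finite, and $\Theta_i$ is supported in $H(D_i)$. Taking $\psi=\phi\circ H$ in \eqref{e:EL} and using \eqref{e:nu}, we see that $\Theta$ is divergence free. Hence its cofactor matrix is a Hessian: there is a convex function $P$ on $\R^2$ with $D^2P=\cof\Theta$.

By Lemma \ref{l:injective}, $\Theta$ has on $H(U)$ the smooth positive definite density $BB^T/\det B$, where $B=DH\circ H^{-1}$. Therefore $V=\nabla P\circ H$ satisfies $DV=\cof DH$ in $U$. We add a linear function to $P$ so that $V-\id\to0$ at infinity, and set
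\[
f=f_W=\tfrac12(H+V),\qquad T(y)=\tfrac12(y+\partial P(y)),
\]
where $\partial P$ is the subdifferential.

\begin{prop}\label{p:f}
The map $f$ is conformal on $U$, with $f'=\partial_zH$ and $f(z)=z+O(1/z)$. For each complementary component $q$ we have $f^*(q)=T(H(q))$. Moreover,
\begin{equation}\label{e:area}
\area(\C\setminus f(U))=\int_U|\partial_{\bar z}H|^2+\pi\sum_ir_i^2 .
\end{equation}
\end{prop}

\begin{proof}
The matrix $Df=\frac12(DH+\cof DH)$ is multiplication by $\partial_zH$. Since $\partial P$ is maximal monotone, the sets $T(y)$ partition the plane into compact convex sets, and $T$ maps continua to continua. Thus $f=T\circ H$ is injective on $U$, and the continua $T(H(q))$ partition the complement of $f(U)$. The set $T(H(q))$ contains the cluster set of $f$ at $q$, so it equals $f^*(q)$.

Apply \eqref{e:EL} to the coordinates of $H$ multiplied by a cutoff. With \eqref{e:nu} this gives
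\[
\int_{U\cap B(0,R)}|DH|^2+2\pi\sum_ir_i^2=\frac12\int_{|z|=R}\partial_r|H|^2\,ds=2\pi R^2+o(1),
\]
because $H=z+a/z+b/\bar z+O(|z|^{-2})$. The curve $f(\{|z|=R\})$ encloses area $\pi R^2+o(1)$. Since $|DH|^2=2|f'|^2+2|\partial_{\bar z}H|^2$, we obtain \eqref{e:area}.
\end{proof}

By the formula for $f'$ and the normalization, locally uniform convergence of minimizers in $U$ implies the same for the maps $f_W$.

\subsection{Components where the constraint is absent}

\begin{prop}\label{p:free}
Let $G$ be a cell disjoint from $W$. If $x\in E\cap G$, then $f^*(x)$ is a point. If $D_i\subset G$, then $Q_i=f^*(D_i)$ is convex, has perimeter at most $2\pi r_i$, and has area at least $\pi r_i^2/2$.
\end{prop}

In particular, $\diam f^*(q)\le\pi r_q$ for all components $q\subset G$. By convexity, the sets $Q_i$ are also uniformly fat:
\begin{equation}\label{e:fat}
\area(Q_i\cap B(y,s))\ge s^2/(2\pi)\qquad\text{for }y\in Q_i,\ 0<s\le\diam Q_i .
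\end{equation}

\begin{proof}
\step{Extending the conjugate function.}
Fix a unit vector $e$, and let $e'$ be its clockwise rotation by a right angle. Then $v=e\cdot V$ is the harmonic conjugate of $e'\cdot H$. The measure $2\pi\,e'\cdot(H-c_j)\,\nu_j$ on $\partial D_j$ has total mass zero. Let $v_j$ be the Poisson integral in $D_j$ of its counterclockwise primitive. Then $\int_{D_j}|\nabla v_j|\le Cr_ja_j$, and the closure $I_j$ of the range of $v_j$ is an interval with
\begin{equation}\label{e:width}
|I_j|\le\pi\int|e'\cdot(H-c_j)|\,d\nu_j\le\pi r_j .
\end{equation}
The form equal to $dv$ on $U$ and to $dv_j$ on $D_j$ is integrable on $G$. It is closed, because \eqref{e:EL} applies to every $\psi\in C_c^\infty(G)$. After adding constants to the $v_j$, we conclude that $v$ and the $v_j$ together form a function in $W^{1,1}_{\mathrm{loc}}(G)$.

Let $x\in G\cap\partial U$. This function is absolutely continuous on almost every small circle $S$ about $x$. By Lemma \ref{l:circles}, for each $\delta>0$ there are arbitrarily small circles $S$ about $x$, each with a closed interval $J$ of length less than $\delta$, such that
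\begin{equation}\label{e:J}
\begin{gathered}
v(S\cap U)\subset J,\qquad I_j\subset J\ \text{ if }D_j\ne D(x)\text{ meets }S,\\
J\cap I_j\ne\emptyset\ \text{ if }D_j=D(x).
\end{gathered}
\end{equation}
In particular, at each $x\in\partial D_j\subset G$ the function $v$ has a cluster value in $I_j$. Since $\partial P$ is locally bounded and has closed graph,
\begin{equation}\label{e:some}
\bigl(e\cdot\partial P(H(x))\bigr)\cap I_j\ne\emptyset\qquad\text{for }x\in\partial D_j\subset G .
\end{equation}

\step{Bounding the subdifferential.}
We claim that
\begin{equation}\label{e:all}
e\cdot\partial P(H(D_i))\subset I_i\qquad\text{for }D_i\subset G.
\end{equation}
Let $y\in H(D_i)$ and $t\in e\cdot\partial P(y)$. Let $\ell$ be the part of the ray $y+\R_+e$ beyond its last point in $H(D_i)$. By monotonicity, every subgradient $p$ at a point of $\ell$ satisfies $e\cdot p\ge t$. The set $Z=(H^{-1})^*(\ell)$ is connected, unbounded, and disjoint from $D_i$, and it accumulates at some $x\in\partial D_i$. Hence it meets a circle $S$ as in \eqref{e:J} at a point $z$.

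If $z\in U\cup E$, then $H(z)\in\ell$, and $z$ is a limit of points of $S\cap U$. If $z\in D_j$, then $\ell$ meets $H(D_j)$, and hence its boundary $H(\partial D_j)$, where \eqref{e:some} applies. In both cases some subgradient $p$ at a point of $\ell$ has $e\cdot p\in J$. Thus $t\le\max J\le\max I_i+\delta$. The opposite ray gives the lower bound, and \eqref{e:all} follows.

For $x\in E\cap G$, the same argument gives $e\cdot\partial P(H(x))\subset J$ for every $J$ as in \eqref{e:J}. Hence $\partial P(H(x))$ is a point, and so is $f^*(x)$. If $r_i=0$, then $Q_i$ is a point by \eqref{e:all}.

\step{Identifying the hole.}
Let $r=r_i>0$ and $K=H(D_i)$. After a translation we may assume that $c_i=0$ and $P(0)=0$. Let $\mu$ be the image of $2\pi r\nu_i$ under $H/r$. By \eqref{e:nu}, it is a measure on the unit circle with barycenter $0$. By Minkowski's theorem in the plane \cite{Schn}, it is the surface area measure of a compact convex set $L$, possibly a segment. The perimeter of $L$ is $2\pi r$. Its width in the direction $e$ is $\frac12\int|e'\cdot u|\,d\mu(u)$, which is the middle term of \eqref{e:width}.

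Let $p_L$ be the support function of $L$. In the angular variable we have $p_L''+p_L=\mu$, which says that $D^2p_L=\cof\Theta_i$ in $B(0,r)$. Hence $P_1=P-p_L$ is convex on $\overline B(0,r)$, and $\partial P(0)=L+\partial P_1(0)$. By \eqref{e:all}, no width of $\partial P(K)$ exceeds the corresponding width of $L$. After translating $L$, we therefore have
\[
\partial P(K)=\partial P(0)=L,\qquad P_1\ge0\ \text{ on }\overline B(0,r).
\]

Let $K_1$ be the convex set $\{y\in\overline B(0,r):P_1(y)=0\}$. If $y\in K$, then $y$ and $0$ have a common subgradient $p\in L$, so $P(y)=p\cdot y\le p_L(y)$. Thus $K\subset K_1$. On the other hand, $P$ is affine on $[0,y]$ for $y\in K_1$, while $D^2P$ is positive definite on $H(U)$. So $K_1$ misses $H(U)$. Since $K$ is a complementary component of $H(U)$, we get $K=K_1$.

We now show that $Q_i=\frac12(K+L)$. The inclusion $T(K)\subset\frac12(K+L)$ is clear. Conversely, let $a\in K$ and $b\in L$. Let $b'$ be the point of $L$ nearest to $a+b$, and put $a'=a+b-b'$. Then $|a'|\le r$, and $a'$ lies in the normal cone $N$ of $L$ at $b'$. We check that $u\cdot a'\le p_K(u)$ for every unit vector $u$.
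\begin{itemize}
\item If $u\in N$, then $u\cdot a'=u\cdot a+u\cdot(b-b')\le u\cdot a$.
\item If $u\notin N$, the maximum of $u\cdot y$ over $N\cap\overline B(0,r)$ is attained on $\partial N$. The function $p_L$ is not linear near a boundary ray of $N$, so the direction of such a ray lies in the support of $\mu$. Hence $\partial N\cap\overline B(0,r)\subset K$.
\end{itemize}
Thus $a'\in K$. Now $P(a')=p_L(a')=b'\cdot a'$ and $b'\in\partial P(0)$, so $b'\in\partial P(a')$. This gives $\frac12(a+b)\in T(K)$.

Finally, $K$ has perimeter at most $2\pi r$, and perimeter is additive under Minkowski sums. Also $\area(K+L)\ge\int p_K\,d\mu=2\pi r^2$. These are the required bounds.
\end{proof}

\begin{lemma}\label{l:boundary}
Let $G$ be a cell disjoint from $W$, and let $D_i\subset G$. Then $f$ extends continuously to $X\cap G$ and is injective on $\partial D_i$. Its modulus of continuity at the points of $\partial D_i$ is the same for all $W$ disjoint from $G$.
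\end{lemma}

\begin{proof}
Continuity at $E\cap G$ follows from Proposition \ref{p:free}. Let $x\in\partial D_i$ and $\delta>0$. Use Lemma \ref{l:circles}, \eqref{e:ug}, and the first step of the preceding proof. We find a circle $S=\partial B(x,s)$, with $s$ bounded below independently of $W$, such that $H$ and $V$ oscillate by at most $\delta$ on $S\cap U$, and $r_j\le\delta$ for all other disks $D_j$ meeting $S$. By (F3), $f^*(S\setminus D_i)$ lies in a closed disk $\Delta$ of radius $C\delta$ that meets $Q_i$. The set $Q_i\cup f^*(S\setminus D_i)$ separates $f(U\cap B(x,s))$ from $\infty$, and $Q_i\cup\Delta$ has connected complement. Hence $f(U\cap B(x,s))\subset\Delta$. This proves the continuity statements.

Suppose that $f(x)=f(x')=y$ for distinct $x,x'\in\partial D_i$. Take $x_n\to x$ and $x_n'\to x'$ in $U$. The convex set $Q_i$ is a point or has interior, so $f(x_n)$ and $f(x_n')$ can be joined in $\C\setminus Q_i$ by paths $\alpha_n$ shrinking to $y$. A subsequence of the continua $(f^{-1})^*(\alpha_n)$ converges to a non-degenerate continuum $A\subset\partial D_i$. By (F3), $f=y$ on $A$.

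Let $\Gamma$ be the boundary of a slightly larger concentric disk contained in $G$. For $\zeta\in A$, let $\gamma_\zeta$ be the radial segment from $\zeta$ to $\Gamma$. For almost every $\zeta$, \eqref{e:ug} and the first step of the preceding proof give
\[
|f(a)-f(b)|\le C\int_{[a,b]\cap U}|DH|\,ds+C\sum_{D_j\cap[a,b]\ne\emptyset}r_j
\]
for $a,b\in\gamma_\zeta\cap U$, and the right side is finite for the whole segment. So $f$, interpolated linearly on the chords cut out by the disks $D_j$, is absolutely continuous on $\gamma_\zeta$. It maps each chord into the convex set $Q_j$, and it joins $y$ to the compact set $f^*(\Gamma)$, which does not contain $y$.

For small $t$, let $u$ be a $1/t$-Lipschitz function with values in $[0,1]$, equal to $1$ on $B(y,t)$ and to $0$ off $B(y,2t)$. Then for almost every $\zeta\in A$,
\[
1\le\int_{\gamma_\zeta\cap U}|\nabla(u\circ f)|\,ds+\sum_{j\ne i,\ D_j\cap\gamma_\zeta\ne\emptyset}\osc_{Q_j}u .
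\]
Integrating in $\zeta$ and using the Cauchy--Schwarz inequality, we get
\[
1\le C\Bigl(\int_\C|\nabla u|^2+\sum_{D_j\subset G}(\osc_{Q_j}u)^2\Bigr)\area\bigl((f^{-1})^*(\overline B(y,2t))\setminus D_i\bigr)
\]
with $C$ independent of $t$. The first factor is bounded by \eqref{e:fat}. The second tends to $0$ by (F1). This is a contradiction.
\end{proof}

\section{Releasing the constraint}\label{s:release}

Where the constraint is imposed, $f_W$ may open a point into a large continuum. Removing the constraint near such a point closes it, but may open another. Following the idea of \cite{HL}, we let the solution decide where the constraint is removed.

\begin{prop}\label{p:release}
Let $W$ be open, $k\in\N$, and $\varepsilon>0$. There are open sets $W_n\subset W$ with $m(W_n)\to m(W)$ such that for each $n$:
\begin{enumerate}[\upshape(i)]
\item every $D_i$ with $i\le k$ lies in a cell disjoint from $W_n$;
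\item $\diam f_{W_n}^*(q)<\pi r_q(H_{W_n})+\varepsilon$ for every complementary component $q$ of $U$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{A grid of constraints.}
Fix $n$. Cover $\C\setminus U$ by cells $G_1,\dots,G_N$, each in the $1/n$-neighborhood of a single component. Let $A_0$ be the union of the closures of such cells around the disks $D_i$, $i\le k$. For small $\delta>0$ and large $M$, choose compact sets
\[
\emptyset=A_l^0=A_l^1\subset A_l^2\subset\dots\subset A_l^M=\overline{G_l}
\]
whose successive differences have diameter at most $\delta$. For $s\in\{0,\dots,M\}^N$ put
\[
A(s)=A_0\cup\bigcup_{l=1}^NA_l^{s_l},\qquad W(s)=W\setminus A(s).
\]
By Lemma \ref{l:small} and \eqref{e:convex}, we can choose $\delta$ so that
\begin{equation}\label{e:neighbors}
\|D(H_{W(s)}-H_{W(s')})\|_{L^2(U)}\le1/n
\end{equation}
whenever $s$ and $s'$ are vertices of the same unit cube.

\step{The fixed point argument.}
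Call $l$ \emph{active} at $s$ if $s_l=0$, or if the inequality in (ii) fails for $W(s)$ and some $q\subset G_l$. By Proposition \ref{p:free}, $l$ is not active when $s_l=M$. Let $\xi(s)$ be the $l$-th basis vector of $\R^N$ if $l$ is the first active index. If no index is active, let $\xi(s)=(-1,\dots,-1)$. Extend $\xi$ piecewise affinely to $[0,M]^N$, using a triangulation of the unit cubes with no new vertices.

We have $\xi_l\ge0$ on the face $s_l=0$ and $\xi_l\le0$ on the face $s_l=M$. By the Poincar\'e--Miranda theorem, $\xi$ has a zero. A vanishing convex combination of our $N+1$ vectors involves all of them. So some unit cube has a vertex $s$ with no active index and, for each $l$, a vertex at which $l$ is active.

Put $W_n=W(s)$ and $B_n=A(s)$. Then (i) and (ii) hold. If $A_l^{s_l}\ne\emptyset$, then $s_l\ge2$, so the $l$-th coordinate is non-zero on the whole cube. Therefore:
\begin{equation}\label{e:witness}
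\begin{gathered}
\text{if }A_l^{s_l}\ne\emptyset,\text{ then }\diam f_{W(s')}^*(q)\ge\varepsilon\\
\text{for some vertex }s'\text{ of the cube and some }q\subset G_l .
\end{gathered}
\end{equation}

\step{Passing to the limit.}
Since $m(W_n)\le m(W)$, it remains to prove that $\liminf m(W_n)\ge m(W)$. Pass to a subsequence realizing the lower limit, along which $H_{W_n}\to H$ locally uniformly in $\C$. Then $f_{W_n}$ converges in $U$ to a conformal map $f$. The gradients of the potentials $P_n$ are uniformly bounded on the image of each large circle. So we may also assume that $P_n-P_n(0)$ converges locally uniformly to a convex function $P$. It follows that
\begin{equation}\label{e:limit}
2f(z)-H(z)\in\partial P(H(z)),\qquad z\in U\cap\C .
\end{equation}
Let $B=\bigcap_j\overline{\bigcup_{n\ge j}B_n}$. By (A3), $H\in\A(W\setminus B)$, and by lower semicontinuity $\E(H)\le\lim m(W_n)$. It suffices to show that $H$ is $g$-AC on $B$, for then $H\in\A(W)$.

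\step{The released set is negligible.}
Let $x\in B\cap E$. The point $x$ lies in no disk $D_i$. Hence, along a subsequence, there are cells $G_l$ with $A_l^{s_l}\ne\emptyset$ that shrink to $x$. By \eqref{e:neighbors}, the maps $f_{W(s')}$ in \eqref{e:witness} also converge to $f$. Thus $\diam f(\partial G)\ge\varepsilon$ for every cell $G\ni x$, and $f$ has more than one cluster value at $x$. By \eqref{e:limit}, $P$ is not differentiable at $H(x)$.

The non-differentiability set of a convex function on $\R^2$ has $\sigma$-finite Hausdorff measure $\mathcal H^1$ \cite{AK}. So the same is true of $H(B\cap E)$. Let $E_0$ be the set of $x\in B\cap E$ for which $g^*(x)$ is a point; it omits only countably many points of $B\cap E$. On the Borel set $E_0$, both $g^*$ and $H$ are continuous and injective, the latter by Lemma \ref{l:injective}. Transport $\mathcal H^1|_{H(E_0)}$ by $g^*\circ H^{-1}$ to a $\sigma$-finite Borel measure $\mu$ in the plane of $U'$. By Lemma \ref{l:ae}(ii),
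\[
\mathcal H^1(H(\gamma^*\cap E\cap B))=\mu(\gamma)=0
\]
for almost every arc $\gamma$. Hence $H$ is $g$-AC on $B$.
\end{proof}

\section{Rigidity of circle domains}\label{s:rigidity}

We first construct a model with convex holes, and then make the holes round.

\begin{prop}\label{p:convex}
Suppose that $g$ is not M\"obius. Then there is a homeomorphism $f$ of $\overline U$ onto its image, conformal on $U$ and fixing $\infty$, such that each $Q_i=f^*(D_i)$ is convex and satisfies \eqref{e:fat}, and $f(E)$ has positive area.
\end{prop}

\begin{proof}
Let $W_0=\C$. By Lemma \ref{l:mobius}, $\id\notin\A(\C)$, so $d=\|D(H_{W_0}-\id)\|_{L^2(U)}>0$. Inductively, let $W_k\subset W_{k-1}$ be one of the sets given by Proposition \ref{p:release} for $W_{k-1}$, $k$, and $\varepsilon=1/k$. Write $H_k=H_{W_k}$ and $f_k=f_{W_k}$.

For each component $q$, choose a cell $G\supset q$ in the $1/k$-neighborhood of $q$ such that $f_k(\partial G)$ lies in the $1/k$-neighborhood of $f_k^*(q)$. Let $\mathcal G_k$ be a finite cover of $\C\setminus U$ by these cells that includes the cells of $D_i$, $i\le k$.

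By \eqref{e:convex}, each step can be made as small as we wish in the Dirichlet norm. Then $f_{k+1}-f_k$ is as small as we wish on any given compact subset of $U$. By Lemma \ref{l:boundary}, the same holds on the circles $\partial D_i$, $i\le k$. We may therefore arrange that $H_k$ and $f_k$ converge to maps $H$ and $f$ with the following properties.
\begin{enumerate}[(a)]
\item $\|D(H-H_0)\|_{L^2(U)}<d$, so that $H\ne\id$.
\item $|f-f_k|\le1/k$ on the boundaries of the cells in $\mathcal G_k$.
\item On $\partial D_i$, $i\le k$, the difference $|f-f_k|$ is less than one third of the minimum of $|f_k(x)-f_k(x')|$ over $x,x'\in\partial D_i$ with $|x-x'|\ge a_i/k$.
\end{enumerate}
The map $f$ is conformal on $U$ and $f'=\partial_zH$. By Proposition \ref{p:exist} and (A3), $H\in\A(\emptyset)$ and $r_i(H_k)\to r_i\coloneqq r_i(H)$.

Let $x\in E$. It lies in a cell of $\mathcal G_k$ belonging to some component $q_k$, and $\diam q_k\to0$. By equicontinuity, $r_{q_k}(H_k)\to0$. By (b) and Proposition \ref{p:release}(ii),
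\[
\diam f^*(x)\le\pi r_{q_k}(H_k)+5/k\to0.
\]

For $k\ge i$, (b) shows that $Q_i=f^*(D_i)$ lies within distance $2/k$ of the convex set $f_k^*(D_i)$. Every Hausdorff limit of these convex sets lies in $f^*(\overline G)$ for all cells $G\supset D_i$, and hence in $Q_i$. Thus $f_k^*(D_i)\to Q_i$. In particular, $Q_i$ is convex, has perimeter at most $2\pi r_i$, and satisfies \eqref{e:fat}. By Lemma \ref{l:boundary} and (c), $f$ extends continuously and injectively to $\partial D_i$. So $f$ is a homeomorphism on $\overline U$.

Each compact subset of $f(U)$ lies in $f_k(U)$ for large $k$, so the omitted area cannot drop in the limit. By \eqref{e:area} and Fatou's lemma,
\[
\area(f(E))\ge\int_U|\partial_{\bar z}H|^2+\sum_i\bigl(\pi r_i^2-\area(Q_i)\bigr).
\]
By the isoperimetric inequality, each term of the sum is non-negative and vanishes only if $Q_i$ is a disk. Suppose that $\area(f(E))=0$. Then $H=f$ is a conformal map of $U$ onto a circle domain. Since $H$ is $\id$-AC on $\C$, Lemma \ref{l:mobius} with $\id$ in place of $g$ shows that $H$ is M\"obius. By the normalization $H=\id$, contradicting (a).
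\end{proof}

We use the cofat case of the main theorem of \cite{N23a}, in the following slightly weakened form. Lengths and areas in this statement are spherical. Sets are uniformly fat if they satisfy a bound of the form \eqref{e:fat} with a common constant.

\begin{theorem}[\cite{N23a}]\label{t:packing}
Let $q_j$, $j\in\N$, be disjoint, uniformly fat closed Jordan regions or points. There are a homeomorphism $\Phi$ of $\widehat\C$ and a non-negative Borel function $\rho\in L^2(\widehat\C)$ such that:
\begin{enumerate}[\upshape(i)]
\item each $p_j=\Phi^{-1}(q_j)$ is a round disk or a point;
\item $\diam\Phi(\gamma)\le\int_\gamma\rho\,ds+3\sum_{p_j\cap\gamma\ne\emptyset}\diam q_j$ for all curves $\gamma$ outside a family of modulus zero;
\item $\int_A\rho^2\le\area(\Phi(A))$ for all Borel sets $A$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:deformation}]
If $\partial U$ has positive area, take $F=\id$. Otherwise, after M\"obius normalizations, we are in the setting of Proposition \ref{p:convex}. Apply Theorem \ref{t:packing} to the sets $Q_i$, supplemented by countably many points of $f(E)$ if $I$ is finite. Note that $\sum(\diam q_j)^2<\infty$ by fatness.

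The set $\Omega=\Phi^{-1}(f(U))$ is a circle domain. By (ii) and (iii), $\Phi$ is a locally $W^{1,2}$ homeomorphism of dilatation $1$ on $\Omega$. After precomposing with a M\"obius or anti-M\"obius map, we may assume that it is conformal on $\Omega$ and fixes $\infty$. Then $F=\Phi^{-1}\circ f$ is a homeomorphism of $\overline U$ onto $\overline\Omega$, conformal on $U$. Radial extension in the disks makes it a homeomorphism of the sphere.

It remains to show that $F(E)$ has positive area. Consider the finite measures
\[
\mu(A)=\area(\Phi(A)),\qquad\lambda(A)=\int_A\rho^2+\sum_j(\diam q_j)^2\,\frac{\area(A\cap p_j)}{\area(p_j)},
\]
where the sum is over the non-degenerate $p_j$. Then $\mu(F(E))>0$, and $\lambda$ is absolutely continuous with respect to area. By the Borel--Cantelli lemma, almost every $y\in f(E)$ satisfies
\begin{equation}\label{e:BC}
\diam q_j=o(\dist(y,q_j))\quad\text{as }j\to\infty .
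\end{equation}

Fix such a point $y$, let $x=\Phi^{-1}(y)$, and let $t$ be small. The disks $p_j$ of radius at most $t$ that meet $B(x,2t)$ lie in $B(x,4t)$. Averaging as in Lemma \ref{l:circles}, we find a circle $S=\partial B(x,s)$ with $t<s<2t$ on which (ii) holds, and on which the integral and these small disks contribute at most $C\lambda(B(x,4t))^{1/2}$.

Only a bounded number of larger disks meet $S$, and their indices tend to infinity as $t\to0$. Since $\Phi(S)$ surrounds $y$, each of them has $\dist(y,q_j)\le C\diam\Phi(S)$. By \eqref{e:BC}, they contribute $o(\diam\Phi(S))$, which can be absorbed in the left side of (ii). Hence
\[
\mu(B(x,t))\le C(\diam\Phi(S))^2\le C'\lambda(B(x,4t))
\]
for all small $t$, with $C'$ independent of $x$.

Choose a compact set $K\subset F(E)$ with $\mu(K)>0$ on which this holds for all $t$ below a common threshold. Cover $K$ by the balls $B(x,t)$ centered on a maximal $t$-separated subset, and let $t\to0$. By bounded overlap, $\mu(K)\le C\lambda(K)$. So $K$ has positive area.
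\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigidity} and Corollary \ref{c:main}]
We recall Sibner's construction \cite{Sib}. Let $\Omega$ be a circle domain whose boundary has positive area, and let $K$ be a compact set of point components with positive area. The images of $K$ under the group generated by the reflections in the boundary circles are pairwise disjoint and miss $\Omega$. So each $\beta$ in the open unit ball of $L^\infty(K)$ extends to an invariant Beltrami coefficient that vanishes off these images. The corresponding quasiconformal map $w_\beta$ is conformal on $\Omega$ and conjugates reflections to reflections. Thus $w_\beta(\Omega)$ is a circle domain.

If $w_\beta$ and $w_{\beta'}$ differ by a M\"obius transformation on $\Omega$, then they do so on $K$, and hence $\beta=\beta'$ almost everywhere. Therefore $\Omega$ is not rigid, and neither is any circle domain conformally equivalent to it. Together with Theorem \ref{t:deformation}, this proves Theorem \ref{t:rigidity}.

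In Corollary \ref{c:main}, (i) clearly implies (ii) and (iii). Suppose that $U$ is not rigid, and apply the construction to $\Omega=F(U)$. The homeomorphisms $w_\beta\circ F$ form the asserted family, and at most one of them is M\"obius on $U$. So (ii) fails. Finally, $\Omega$ is infinitely connected, so its conformal automorphism group is countable. Each M\"obius class of domains therefore contains $w_\beta(\Omega)$ for only countably many $\beta$, and (iii) fails.
\end{proof}

\end{document}
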